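# Polynomial and almost polynomial bounds for approximate rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative structure theorem for finite $K$-approximate subrings of arbitrary rings. Up to a commensurability factor $K^{(\log\log K)^{O(1)}}$, such a set is closed under multiplication and contains an ideal of the ring it generates, with nilpotent quotient of class $O(\log K)$. Previously no explicit factor was known. We obtain polynomial bounds in two cases. In bounded characteristic, every approximate subring, finite or infinite, is $K^{O(1)}$-commensurable with a subring. In a $\mathbb Q$-algebra of any dimension, a finite approximate subring is covered by $K^{O(1)}$ cosets of a nilpotent subalgebra. The same holds over $\mathbb F_p$ for sets of size at most $p^{1-\delta}$.

## 1. Introduction

Rings are associative, but need not be commutative or unital. Logarithms are to base 2. We write $nA$ for the $n$-fold sumset, $AB=\{ab:a\in A,\ b\in B\}$, and $\langle A\rangle$ for the subring generated by $A$. For a ring $S$, the ideal $S^m$ is the additive group generated by the products of $m$ elements.

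A set is *symmetric* if $0\in A=-A$. Let $[A:B]$ be the least number of additive translates of $B$ that cover $A$. Two sets are *$L$-commensurable* if $[A:B],[B:A]\le L$. A *$K$-approximate subring* is a symmetric set $X$ with $[(X+X)\cup XX:X]\le K$.

### Previous results

Polynomial sum–product theorems are known in prime fields [BKT]. They are also known for sets with few zero divisors, and for algebras of bounded dimension with constants depending on the dimension [T]. The results without such hypotheses are qualitative.

Krupiński [K] constructed locally compact models of approximate rings. He deduced that, in characteristic $q>0$, a $K$-approximate subring is $C(K,q)$-commensurable with a subring contained in $4X+X\cdot4X$. The proof gives no bound on $C(K,q)$.

Krupiński and Machado [KM, Theorem 1.3] proved the general structure theorem. Every finite $K$-approximate subring $X$ is $N_2(K)$-commensurable with an $N_1(K)$-approximate subring $Y\subseteq 4X+X\cdot4X$ such that $\langle Y\rangle$ has an ideal $I\subseteq Y_{N_3(K)}$ with nilpotent quotient of class at most $N_4(K)$. Here $Y_0=Y$ and $Y_{n+1}=Y_n+Y_n+Y_nY_n$.

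They obtain polynomial $N_1$, together with either $N_3=1$ or $N_4\le4\log K$, but no bound on $N_2$. Their Problem 1.5 asks for explicit bounds, and specifically whether $N_1,N_2,N_3$ can be polynomial and $N_4$ logarithmic.

### New results

In the following statements, $C$ and $c$ are positive absolute constants.

**Theorem A (all rings).** *Let $X$ be a finite $K$-approximate subring, $K\ge16$, and put $L=K^{(\log\log K)^C}$. There are a symmetric set $Y$, $L$-commensurable with $X$, and an integer $m\le C\log K$ such that*
$$YY\subseteq Y\qquad\text{and}\qquad \langle Y\rangle^m\subseteq Y.$$
*Moreover, the Krupiński–Machado theorem holds with the simultaneous bounds*
$$N_1=K^{O(1)},\qquad N_2=L,\qquad N_3=O(\log L),\qquad N_4=O(\log K).$$

**Theorem B (bounded characteristic).** *Let $qR=0$ for a positive integer $q$, and let $K\ge2$. Every $K$-approximate subring of $R$, finite or infinite, is $K^{Cq^3}$-commensurable with a subring.*

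**Theorem C (zero or large characteristic).** *Let $X$ be a finite $K$-approximate subring of an $\mathbb F$-algebra, $K\ge2$.*

1. *If $\mathbb F=\mathbb Q$, then $X$ is covered by $K^C$ cosets of a nilpotent subalgebra.*
2. *If $\mathbb F=\mathbb F_p$ and $|X|\le p^{1-\delta}$ with $0<\delta<1$, then $X$ is covered by $K^{C/\delta}$ cosets of a nilpotent subalgebra.*

Theorem A supplies the explicit bounds requested in [KM]. Three of them are as good as requested, and $N_2$ misses by a power of $\log\log K$ in the exponent. Theorem B answers the problem completely in bounded characteristic (see §5.3). Theorem C extends the Bourgain–Katz–Tao theorem, in its approximate-ring form, to algebras of any dimension.

We do not obtain polynomial $N_2$ in every ring. Theorem B does not place the subring inside $4X+X\cdot4X$, and Theorem C does not bound the nilpotency class.

**Corollary D (sum–product).** *Let $A$ be a finite nonempty subset of a ring, and put $\sigma(A)=\max(|A+A|,|A+AA|)$.*

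1. *Suppose the ring is a $\mathbb Q$-algebra and no coset of a nilpotent subalgebra contains more than $\nu$ points of $A$. Then $\sigma(A)\ge c|A|(|A|/\nu)^c$.*
2. *In any ring, suppose that every subring $S$ satisfying $|S^m|\le|A|^{1+\delta}$ for some $m$ has at most $|A|^{1-\delta}$ points of $A$ in each coset. If $|A|$ is large in terms of $\delta>0$, then $\sigma(A)\ge |A|^{1+\delta/(\log\log|A|)^C}$.*

For example, $\sigma(A)\ge c|A|^{1+c}$ for every finite set of $n\times n$ Hermitian matrices, with $c$ independent of $n$. In the corresponding statement [KM, Theorem 1.1], the growth factor is an unspecified unbounded function.

### Sharpness

The interval $\{-N,\dots,N\}\subseteq\mathbb Z$ shows that a power of $K$ must be lost. Intervals in $\mathbb F_p$ of length about $p^{1-\delta}$ show that the exponent in Theorem C(2) has the right order.

The order of $m$ in Theorem A is also optimal. In $t\mathbb Z[t]/(t^{s+1})$, take $X=\{\sum a_it^i:|a_i|\le N^{i^2}\}$ with $N\ge s$ arbitrarily large. Then $K\le2^s$. Any subring $S$ with $[X:S]\le N$ contains a nonzero integer multiple of $t$, so $S^s$ is infinite.

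### Method

As [KM] suggests, we start from Freiman's theorem. The main new ingredient for Theorems A and B is a *sandwich lemma* (Lemmas 3.3 and 3.4). It uses the fact that left and right multiplication commute to produce an exact inclusion $VMV\subseteq U$ at small cost. Theorem C has an independent proof, by an extremal argument that uses no Freiman theorem.

## 2. Preliminaries

We use the following standard facts freely.

* We have $[A:C]\le[A:B][B:C]$ and $[A+A':B+B']\le[A:B][A':B']$. Also $[\phi A:\phi B]\le[A:B]$ for additive homomorphisms $\phi$. For subgroups, $[A:B]$ is the index of $A\cap B$ in $A$.
* Let $B$ be symmetric. Then $A$ splits into $[A:B]$ parts whose difference sets lie in $2B$. Call a set *$B$-separated* if no difference of distinct elements lies in $B$. A maximal $B$-separated subset of $A$ has at least $[A:B]$ elements. A $2B$-separated subset has at most $[A:B]$ elements.
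* (Ruzsa covering.) For finite nonempty $A,B$, we have $A\subseteq F+B-B$ for some $F\subseteq A$ with $|F|\le|A+B|/|B|$.
* (Plünnecke–Ruzsa.) If $|A+B|\le K|A|$, then $|iB-jB|\le K^{i+j}|A|$.

We also use four theorems. In (F1)–(F3), $A$ is a finite nonempty subset of an abelian group, $|A+A|\le K|A|$, and $K\ge4$.

**(F1)** [R, Theorem 1.4]. For some $d=O(\log K\log\log K)$, the set $A$ is covered by $2^d$ translates of a set $P=H+\phi(\mathbb Z^{e}\cap Q)$ with $|P|\le2^d|A|$. Here $H$ is a subgroup, $\phi$ is a homomorphism, $e\le d$, and $Q\subseteq\mathbb R^e$ is a symmetric convex body.

**(F2)** [GGMT2]. If the group is killed by $q$, then $A$ is covered by $K^{O(q^3)}$ cosets of a subgroup of size at most $|A|$.

**(F3)** [GGMT1, GMT]. If the group is a real vector space, then an affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|A|$ points of $A$.

**(F4)** [K, Fact 2.1 and Theorem 5.2]. If $X$ is an approximate subring, then each set $X_n$, defined by the recursion in §1, has $[X_n:X]<\infty$. In positive characteristic, $4X+X\cdot4X$ contains a subring $S_0$ with $[X:S_0]<\infty$.

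*Deduction of Corollary D.* Put $K=\sigma(A)/|A|$ and $B=A\cup AA$. Then $|A+B|\le2K|A|$, so $|3B-2B|\le(2K)^5|A|$. Ruzsa covering gives $[2B-2B:A-A]\le(2K)^5$. Hence $A-A$ is a $(2K)^5$-approximate subring, of size at most $K^2|A|$.

Part 1 now follows from Theorem C. In part 2, Theorem A applied to $A-A$ forces $LK^2\ge|A|^\delta$, and $K\le|A|^2$ gives the claim. ∎

## 3. Lemmas on products

### 3.1 Multipliers with a small covering number

The first lemma uses a device from the study of tensor ranks: fix one variable at random and pass to its kernel (compare [L]).

**Lemma 3.1.** *Let $X$ be a finite $K$-approximate subring, $P$ a finite symmetric set, and $N\ge1$. Suppose that $K$, $[X:P]$, $[P:X]$ and $[8(N+1)P:P]$ are at most $b$, where $b\ge2$. Then there is a symmetric $Q\subseteq2P$ with $|Q|\ge b^{-3}|P|$ and*
$$[xP:P]\le b^{17}\qquad(x\in NQ).$$
*If $P$ is a subgroup, so is $Q$.*

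*Proof.* For $t\in X$ we have $[Pt:P]\le[P:X][Xt:X][X:P]\le b^3$. Hence $Q_t=\{s\in2P:st\in2P\}$ has at least $b^{-3}|P|$ elements.

Put $P^*=2(N+1)P$. Call $s\in P^*$ *good* if $T_s=\{t\in X:st\in P^*\}$ has at least $b^{-6}|X|$ elements, and *bad* otherwise. For good $s$, Ruzsa covering gives $[X:T_s-T_s]\le b^7$, so $[sP:2P^*]\le b^8$.

By averaging, there is $t\in X$ for which the number of bad $s$ with $st\in P^*$ is at most
$$b^{-6}|P^*|\le b^{-5}|P|\le|Q_t|/4.$$
Take $Q=Q_t$. Every $s\in(N+1)Q$ has $s,st\in P^*$. So for each $x\in NQ$ there is $s\in Q$ with both $s$ and $s+x$ good. Then $xP\subseteq(s+x)P-sP$ is covered by $b^{16}$ translates of $4P^*$, and hence by $b^{17}$ translates of $P$. ∎

### 3.2 A common target for the multipliers

The next lemma is a covering-number analogue of Flanders' theorem on spaces of matrices of bounded rank. Its proof adapts a rank-halving argument of Haramaty and Shpilka [HS].

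**Lemma 3.2.** *Let $Q,U$ be symmetric and $A$ finite and nonempty. Let $m\ge1$ and the integer $J\ge1$ satisfy $m^{(2/3)^J}<2$. Suppose that*
$$[x\cdot 3^J(A-A):U]\le m\qquad(x\in2^JQ).$$
*Then there are $A'\subseteq A$ with $|A'|\ge m^{-3}|A|$, elements $x_0,\dots,x_{J-1}\in2^JQ$, and $n=2^{O(J^2)}$ such that*
$$Q(A'-A')\subseteq n\Big(U+\sum_jx_j(A-A)\Big).$$
*If instead $Q,U,A$ are subgroups, possibly infinite, then there are subgroups $A'\le A$ and $U'\ge U$ with $[A:A'],[U':U]\le m^3$ and $QA'\subseteq U'$.*

*Proof.* Put $m_j=m^{(2/3)^j}$, $A_0=A$ and $U_0=U$. We construct $A_j$ and symmetric $U_j$ so that
$$[x\cdot3^{J-j}(A_j-A_j):U_j]\le m_j\qquad(x\in2^{J-j}Q).\tag{1}$$
Given (1) for some $j<J$, set $Y=3^{J-j-1}(A_j-A_j)$ and $\tilde U=(2\cdot3^J)U_j$.

If $[xY:8\tilde U]\le m_{j+1}$ for all $x\in2^{J-j-1}Q$, take $x_j=0$, $A_{j+1}=A_j$ and $U_{j+1}=8\tilde U$.

Otherwise choose $x_j\in 2^{J-j-1}Q$ violating this bound. There is $E_0\subseteq Y$ with $|E_0|>m_j^{2/3}$ and $x_j(y-\bar y)\notin8\tilde U$ for distinct $y,\bar y\in E_0$. By (1), there is $A_{j+1}\subseteq A_j$ of relative size at least $1/m_j$ with $x_j(A_{j+1}-A_{j+1})\subseteq2U_j$. Put
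$$Y'=3^{J-j-1}(A_{j+1}-A_{j+1}),\qquad U_{j+1}=8\tilde U+2(x_jY).$$
Then $Y'\subseteq Y$ and $x_jY'\subseteq\tilde U$.

Fix $x\in2^{J-j-1}Q$. Let $E\subseteq Y'$ satisfy $x(u-\bar u)\notin U_{j+1}$ for distinct $u,\bar u\in E$. To each $(y,u,v)\in E_0\times E\times E$ associate the pair
$$\big(x(y+v),\ (x+x_j)(y+v+u)\big).$$
By (1), each coordinate lies in one of at most $m_j$ fixed translates of $\tilde U$.

Suppose $(y,u,v)$ and $(\bar y,\bar u,\bar v)$ give the same two translates. Subtracting the first coordinate from the second, and using $x_jY'\subseteq\tilde U$, gives
$$x_j(y-\bar y)+x(u-\bar u)\in8\tilde U.$$
This forces $u=\bar u$, and then $y=\bar y$. The first coordinate then gives $x(v-\bar v)\in2\tilde U$, so $v=\bar v$. Thus $|E_0||E|^2\le m_j^2$, and so $|E|\le m_{j+1}$. Taking $E$ maximal proves (1) for $j+1$.

Since $m_J<2$, each set $x(A_J-A_J)$ with $x\in Q$ lies in one translate of $U_J$. It contains $0$, so it lies in $2U_J$. The conclusion follows from $\prod m_j\le m^3$ and $U_{j+1}\subseteq(16\cdot3^J)(U_j+x_j(A-A))$.

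For subgroups, the same argument works with $A_{j+1}=\{a\in A_j:x_ja\in U_j\}$ and $U_{j+1}=U_j+x_jA_j$. Both steps have index at most $m_j$. ∎

### 3.3 The sandwich lemma

Both versions of the lemma assume that
$$VM\cup MV\subseteq M^+,\qquad VU^-\cup U^-V\subseteq U.\tag{2}$$
The conclusion allows $M$ to be much larger than $U$.

**Lemma 3.3.** *Let $V,M,M^+,U,U^-$ be additive subgroups satisfying (2), with $[M^+:U^-]\le m$. Then $V'MV'\subseteq U$ for some subgroup $V'\le V$ of index at most $m^2$.*

*Proof.* Put
$$N_l=\{u\in M^+:Vu\subseteq U\},\qquad N_r=\{u\in M^+:uV\subseteq U\}.$$
Both contain $U^-\cap M^+$, so $\Phi=[M^+:N_l][M^+:N_r]\le m^2$. Both can only grow when $V$ shrinks.

Suppose $VwV\not\subseteq U$ for some $w\in M$. Then $a=[Vw:N_r]$ and $b=[wV:N_l]$ are finite and at least 2. By symmetry, assume $a\le b$.

Replace $V$ by $V_1=\{x\in V:xw\in N_r\}$, which has index $a$. Since $V_1wV\subseteq U$, the new $N_l$ contains $N_l+wV$. So $\Phi$ falls by a factor of at least $b\ge a$. The process therefore stops, at total index at most $m^2$. ∎

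**Lemma 3.4.** *Let $A$ be finite and nonempty, and put $V=A-A$. Let $M,M^+,U,U^-$ be symmetric sets satisfying (2). Suppose $[3\Delta M^+:U^-]\le2^\Delta$ for an integer $\Delta\ge2$. Then there is $A'\subseteq A$ with $|A'|\ge2^{-8\Delta\log\Delta}|A|$ and*
$$(A'-A')M(A'-A')\subseteq n(\Delta)U,\qquad\text{where } n(\Delta)=2(6\Delta)^{\lfloor\log\Delta\rfloor+1}.$$

*Proof.* For $B\subseteq A$, call $w\in M$ *left $(m,\rho)$-split on $B$* if $B$ has a partition into at most $m$ parts $C$ with
$$(C-C)\,w\,(B-B)\subseteq\rho U.$$
Define *right split* using $(B-B)w(C-C)$, and let *split* mean left or right split. These properties pass to subsets of $B$.

The set $Aw$ lies in a translate of $M^+$. So $A$ has a partition into at most $2^\Delta$ parts with $(C-C)w\subseteq2U^-$. Hence every $w\in M$ is $(2^\Delta,2)$-split on $A$.

**Claim.** Suppose every $w\in M$ is $(m,\rho)$-split on $B$, where $m,\rho\ge2$. Then there is $B'\subseteq B$, with $|B'|\ge2^{-4\Delta}|B|$, on which every $w\in M$ is $(\sqrt m,6\Delta\rho)$-split.

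After $\lfloor\log\Delta\rfloor+1$ applications of the claim we have $m<2$. Every partition then has one part, which proves the lemma.

To prove the claim, put $\sigma=3\Delta\rho$ and $B_1=B$, and write $V_i=B_i-B_i$. If every $w$ is $(\sqrt m,2\sigma)$-split on $B_i$, stop. Otherwise choose $w_i$ that is not.

This element is still $(m,\rho)$-split on $B_i$. Suppose it is left split, and call this a *left step*; right steps are symmetric. Let $B_{i+1}$ be a largest part, so that
$$|B_{i+1}|\ge|B_i|/m,\qquad V_{i+1}w_iV_i\subseteq\rho U.\tag{3}$$
Choose $E_i\subseteq B_i$ maximal subject to
$$V_iw_i(z-z')\not\subseteq\sigma U\quad\text{for distinct }z,z'\in E_i.\tag{4}$$
Maximality makes $w_i$ right $(|E_i|,2\sigma)$-split on $B_i$. Therefore $|E_i|>\sqrt m$.

Consider any $t\le3\Delta$ left steps, and the sums $\sum_iw_iz_i$ over these steps with $z_i\in E_i$. All these sums lie in one translate of $tM^+$. We show that distinct tuples $(z_i),(z_i')$ give sums whose difference is outside $2U^-$.

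Let $i$ be the last index at which the tuples differ. By (4), some $x\in V_i$ has $xw_i(z_i-z_i')\notin\sigma U$. For each earlier index $j$, we have $x\in V_{j+1}$, so (3) gives $xw_j(z_j-z_j')\in\rho U$. If the difference of the sums were in $2U^-$, multiplying it by $x$ would give
$$xw_i(z_i-z_i')\in(2+(t-1)\rho)U\subseteq\sigma U,$$
a contradiction.

It follows that $m^{t/2}\le[tM^+:U^-]\le2^\Delta$. In particular $t=2\Delta+1$ is impossible. So the total number $t$ of left steps is finite and satisfies $m^t\le2^{2\Delta}$. The same holds for right steps, and (3) proves the claim. ∎

## 4. Proof of Theorem B

For an additive subgroup $H$, let $H^+$ be the additive group generated by $H\cup HH$.

**Proposition 4.1.** *In any ring, if $[H^+:H]\le m$, then there is a subring $S\subseteq H^+$ with $[H:S]\le m^8$.*

*Proof.* Apply Lemma 3.3 with $V=M=U^-=H$ and $M^+=U=H^+$. This gives $V_1\le H$ of index at most $m^2$ with $V_1HV_1\subseteq H^+$.

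Apply it again with $V=U^-=V_1$, $M=U=V_1^+$ and $M^+=H^+$. Since $[H^+:V_1]\le m^3$, we get $V_2\le V_1$ of index at most $m^6$ with $V_2V_1^+V_2\subseteq V_1^+$.

Products of one or two elements of $V_2$ lie in $V_1^+$. By induction, so do all longer products. Take $S=\langle V_2\rangle$. ∎

*Proof of Theorem B.* We may assume $R=\langle X\rangle$ and $K\ge4$. Take $S_0$ from (F4), or $S_0=0$ if $X$ is finite. Since $X\cdot4X\subseteq4(XX)$, we have $[S_0:X]\le K^{11}$.

Apply (F2) to the finite image of $X$ in the additive group $R/S_0$. Let $P$ be the preimage of the resulting subgroup. Then $[X:P]\le K^{O(q^3)}$. Ruzsa covering in $R/S_0$, applied to the largest part of the image of $X$ in one coset, gives $[P:2X+S_0]\le K^{O(q^3)}$. So $K,[X:P],[P:X]\le b$ for some $b=K^{O(q^3)}$.

We claim there is a subgroup $Q\le P$ of index at most $b^3$ with $[xP:P]\le b^{17}$ for all $x\in Q$. For finite $X$, this is Lemma 3.1.

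For infinite $X$, let $G$ be the additive group generated by $X\cup P$. The group $G/S_0$ is finitely generated and killed by $q$, so it is finite. Let $g_1,\dots,g_e$ be coset representatives. By (F4),
$$P_0=\{s\in S_0:g_is,\ sg_i\in S_0\text{ for all }i\}$$
has finite index in $S_0$. Also $GP_0\cup P_0G\subseteq P$. So for $s,t\in G$, the condition $st\in P$ depends only on their classes in the finite group $G/P_0$. The proof of Lemma 3.1 now applies with all cardinalities computed in $G/P_0$. This proves the claim.

Lemma 3.2, with $A=Q$ and $U=P$, gives subgroups $H\le Q$ and $U'\ge P$ with $[Q:H],[U':P]\le b^{51}$ and $HH\subseteq U'$. Hence $H^+\subseteq U'$ and $[H^+:H]\le b^{105}$. The subring given by Proposition 4.1 is $b^{O(1)}$-commensurable with $X$. ∎

## 5. Proof of Theorem A

Put $k=\lceil\log K\rceil$. By increasing $K$, we may assume that $k$ exceeds a suitable absolute constant.

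### 5.1 An exact contraction

**Proposition 5.1.** *There are finite symmetric sets $V,W$ and a number $\Delta$, with $k\le\Delta\le k(\log k)^{O(1)}$, such that*
$$V\cup VV\subseteq W,\qquad V(W+W)V\subseteq W,\tag{5}$$
$$[X:V]\le2^\Delta,\qquad[nW:X]\le(2n)^\Delta\quad(n\ge1).\tag{6}$$

*Proof.* Apply (F1) to $X$. Volume packing gives $[nP:P]\le(2n+1)^d$. Ruzsa covering, applied to the largest part of $X$ in one translate of $P$, gives $[P:2X]\le2^{O(d)}$. So for some $D$ with $k\le D=O(k\log k)$,
$$[X:P],\ [P:X]\le2^D,\qquad[nP:P]\le n^D\quad(n\ge1).$$
Put $\ell=\log D$. For nonempty $A\subseteq2P$, Ruzsa covering gives
$$[P:A-A]\le3^D|P|/|A|.\tag{7}$$
We construct sets $A_2\subseteq A_1\subseteq A_0\subseteq2P$, and write $V_i=A_i-A_i$.

*Products of two elements.* Let $J=\lceil2\ell\rceil$. Lemma 3.1 with $N=2^J$ gives $Q\subseteq2P$ such that $|Q|\ge2^{-O(D\ell)}|P|$ and $[xP:P]\le2^{O(D\ell)}$ for $x\in2^JQ$.

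Lemma 3.2 applies with $A=Q$, $U=P$ and $m=2^{O(D\ell)}$, because $(3/2)^J\ge D^{1.1}$. It gives $A_0$ with $|A_0|\ge2^{-O(D\ell)}|P|$. Since $V_0\subseteq2Q$, we obtain
$$V_0\cup V_0V_0\subseteq Z:=n_0(P+x_0P+\dots+x_{J-1}P),\qquad n_0=2^{O(\ell^2)}.$$
The set $nZ$ is a sum of $J+1$ sets, each covered by $(nn_0)^D2^{O(D\ell)}$ translates of $P$. Hence
$$[nZ:P]\le(2n)^{O(D\ell^3)}\qquad(n\ge1).\tag{8}$$

*Products of three elements.* Apply Lemma 3.4 to $A_0$ with
$$M=U^-=V_0,\qquad M^+=U=Z,\qquad\Delta_1=\lceil D\ell^5\rceil.$$
Its hypothesis holds, since (7) and (8) give $[3\Delta_1Z:V_0]\le2^{O(D\ell^4)}$. We obtain $A_1$ with $|A_1|\ge2^{-O(D\ell^6)}|P|$ and $V_1V_1V_1\subseteq n_1Z$, where $n_1=2^{O(\ell^2)}$.

*Contraction.* Let $\Delta_2=\lceil D\ell^7\rceil$ and $n_2=n(\Delta_2)=2^{O(\ell^2)}$. Put
$$U^-=V_1,\quad U=V_1\cup V_1V_1,\quad W=n_2U,\quad M=2W,\quad M^+=2n_2n_1Z.$$
Condition (2) holds for $V_1$. By (7) and (8), $[3\Delta_2M^+:V_1]\le2^{O(D\ell^6)}\le2^{\Delta_2}$. Lemma 3.4 gives $A_2$ with $|A_2|\ge2^{-O(D\ell^8)}|P|$ and $V_2(2W)V_2\subseteq W$.

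Take $V=V_2$ and $\Delta=D\ell^9$. Then (5) holds, and (6) follows from (7), (8) and $W\subseteq n_2Z$. ∎

### 5.2 Nilpotency

Let $G$ be the additive group generated by $W$. Let $\mathcal T$ be the set of maps $w\mapsto xwz$ with $x,z\in V$. By (5), each $T\in\mathcal T$ is an endomorphism of $G$, and
$$T(2iW)\subseteq iW\qquad(i\ge1).\tag{9}$$
By induction on length, (5) also shows that every product of elements of $V$ lies in $W$.

**Step 1: a scale with small doubling.** Put $B_j=2X\cap2^jW$. By (6), $2^{-\Delta}|X|\le|B_j|\le2^k|X|$ for $j\ge1$. So some $1\le j\le3\Delta/k+4$ has $|B_{j+3}|\le2^k|B_j|$. Put $B=B_j$.

The set $3B$ lies in $6X\cap2^{j+2}W$. It therefore splits into at most $K^5$ parts whose difference sets lie in $B_{j+3}$. Hence
$$|3B|\le2^{6k}|B|.\tag{10}$$
Fix $n=2^{j+3}k$. Then $\log n\le(\log k)^{O(1)}$.

**Step 2: linearization.** Let $\Gamma$ be the set of homomorphisms $\chi:G\to\mathbb R/\mathbb Z$ that map $nW$ into $[-1/8,1/8]$. Put $H=\bigcap_{\chi\in\Gamma}\ker\chi$.

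Define $\theta:nW\to\ell^\infty(\Gamma)$ by letting $\theta(w)(\chi)$ be the representative of $\chi(w)$ in $[-1/8,1/8]$. Then $\theta(w+w')=\theta(w)+\theta(w')$ whenever $w,w',w+w'\in nW$. Also $\theta(w)=0$ exactly when $w\in H$.

For $\chi\in\Gamma$ and $T\in\mathcal T$, (9) shows that $\chi T$ and $2\chi T$ belong to $\Gamma$. Thus
$$\theta(Tw)(\chi)=\theta(w)(\chi T)=\tfrac12\theta(w)(2\chi T).$$
The first equality says that $\theta(Tw)=T^*\theta(w)$ for a linear operator $T^*$. The second gives $\|\theta(Tw)\|_\infty\le\frac12\|\theta(w)\|_\infty$.

Let $E_i$ be the real span of $\theta(\mathcal T^iW)$. These spaces decrease, and $E_{i+1}=\sum_TT^*E_i$. Since $\mathcal T^iW$ lies in the finite set $W$, the contraction implies $E_i=0$ for large $i$. If two consecutive spaces are equal, the sequence is constant from then on. So it decreases strictly until it reaches zero.

**Step 3: $E_r=0$ for some $r=O(k)$.** Let $\Phi$ be a largest fibre of $\theta|_B$. Choose one $b\in2B$ for each value in $\theta(2B)$. The sets $b+\Phi\subseteq3B$ are disjoint, so (10) gives
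$$|\theta(B)+\theta(B)|\le|3B|/|\Phi|\le2^{6k}|\theta(B)|.$$
By (F3) and Ruzsa covering, $\theta(B)$ meets at most $2^{O(k)}$ cosets of some subspace $E$ of dimension $O(k)$.

By (6) and Ruzsa covering, $kW\subseteq F+B_1-B_1$ with $F\subseteq kW$ and $|F|\le2^{O(\Delta\log k)}$. Hence $\theta(kW)$ meets at most $2^{O(\Delta\log k)}<2^{k^2}$ cosets of $E$.

Suppose $s_1,\dots,s_k\in\mathcal T^kW$ have images under $\theta$ that are linearly independent modulo $E$. By (9), $a_is_i\in W$ for all integers $0\le a_i<2^k$. The sums $\sum a_is_i\in kW$ then map to $2^{k^2}$ distinct cosets of $E$, a contradiction.

So $\dim E_k\le\dim E+k$. Step 2 now gives $E_r=0$ for some $r=O(k)$. Equivalently,
$$\mathcal T^rW\subseteq H.\tag{11}$$

**Step 4: $H\subseteq2k^4nW$.** This is the usual Fourier argument for sets of polynomial growth (compare [S]). By (6), $|k^4nW|\le2^{o(k^2)}|W|$. So there is $1\le i\le k^2$ for which $C=inW$ satisfies $|C+nW|\le1.1|C|$.

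Let $\mu$ be the uniform probability measure on $C$. Translation by $w\in nW$ changes $\mu$ by at most $0.2$ in $\ell^1$. Therefore
$$|1-e^{2\pi\mathrm i\chi(w)}|\,|\hat\mu(\chi)|\le0.2,$$
and so $|\hat\mu(\chi)|\le1/2$ for $\chi\notin\Gamma$.

Put $l=k^2$. For $h\in H$, Fourier inversion and Parseval's identity give
$$|\mu^{*2l}(0)-\mu^{*2l}(h)|\le2\cdot4^{1-l}/|C|.$$
On the other hand, Cauchy–Schwarz gives $\mu^{*2l}(0)\ge1/|lC|\ge2^{-o(k^2)}/|C|$. So $\mu^{*2l}(h)>0$, and $h\in2lC\subseteq2k^4nW$.

**Step 5: conclusion.** Let $S=\langle V\rangle$ and $m=2r+1$. Every product of at least $m$ elements of $V$ lies in $\mathcal T^rW$. By (11), $S^m\subseteq H$. Put
$$Y=S^m+\{v_1\cdots v_i:i\ge1,\ v_1,\dots,v_i\in V\}.$$
This set is symmetric, generates $S$ and contains $S^m$. It is closed under multiplication because $S^m$ is an ideal. Finally,
$$V\subseteq Y\subseteq H+W\subseteq3k^4nW.$$
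By (6), $Y$ is $2^{k(\log k)^{O(1)}}$-commensurable with $X$. This proves the first assertion of Theorem A.

### 5.3 The Krupiński–Machado parameters

We have found a subring $S$ with $[X:S]\le L$ and $[S^m:X]\le L$. Put $Y'=2X\cap S$ and $I=\langle Y'\rangle^m$.

The set $(Y'+Y')\cup Y'Y'$ lies in $S$ and is covered by $K^{O(1)}$ translates of $X$. It is therefore covered by as many translates of $Y'$. Also $[X:Y']\le L$ and $[Y':X]\le K$. This gives the bounds on $N_1$, $N_2$ and $N_4$.

Since $[I:X]\le L$, the set $Y'\cap I=2X\cap I$ has density at least $1/L$ in the finite group $I$. Let $C_0$ be the union of this set and the set of products of $m$ elements of $Y'$. Put $C_{i+1}=C_i\cup Y'C_i$.

The additive groups generated by the $C_i$ have index at most $L$ in $I$. They increase strictly until they equal $I$, which therefore happens for some $i\le\log L$. A symmetric generating set of density at least $1/L$ generates a finite group in at most $3L$ steps. So every element of $I$ is a sum of at most $3L$ products, each of at most $m+\log L$ elements of $Y'$. This gives $N_3=O(\log L)$ and completes the proof of Theorem A. ∎

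For finite $X$ in characteristic $q$, the same argument applies to the subring from Theorem B, with $m=1$ and $L=K^{O(q^3)}$. This gives all the bounds requested in [KM, Problem 1.5] when $q$ is bounded.

## 6. Proof of Theorem C

For $\mathbb F=\mathbb Q$, set $\delta=1/2$. Let $\varepsilon=c\delta$, where $c>0$ is a sufficiently small absolute constant. Implied constants do not depend on $c$ or $\delta$.

### 6.1 Entropy

Random variables are finitely supported. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. The Ruzsa distance is
$$d(\xi,\zeta)=\mathbf H(\xi'-\zeta')-\tfrac12\mathbf H(\xi)-\tfrac12\mathbf H(\zeta),$$
where $\xi',\zeta'$ are independent copies of $\xi,\zeta$. We use the following facts from [GGMT1, GMT].

**(E1)** The distance satisfies the triangle inequality. Also $|\mathbf H(\xi)-\mathbf H(\zeta)|\le2d(\xi,\zeta)$ and $d(\xi,-\zeta)\le3d(\xi,\zeta)$.

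**(E2)** For independent variables, $\mathbf H(\alpha+\beta+\xi)+\mathbf H(\xi)\le\mathbf H(\alpha+\xi)+\mathbf H(\beta+\xi)$.

**(E3)** If $\alpha$ is independent of $(\xi,\zeta)$, then $\mathbf H(\xi-\zeta)+\mathbf H(\alpha)\le\mathbf H(\xi-\alpha)+\mathbf H(\alpha-\zeta)$.

**(E4)** [GMT, Propositions 1.2 and 1.3]. Suppose $d(\xi,\zeta)\le\eta$, and write $U_A$ for a uniform variable on $A$. There is a finite nonempty set $A$ with $d(U_A,\zeta)\le6\eta+1$ and $|A-A|\le2^{12\eta+2}|A|$. If $\eta\le\eta_0$, where $\eta_0>0$ is absolute, there is a finite subgroup $H$ with $d(U_H,\zeta)\le12\eta$.

### 6.2 An extremal configuration

We choose an extremal configuration in the spirit of Petridis [P] and of [GGMT1]. The purpose is to make the errors in every quotient small relative to the entropy of that quotient, even when this entropy is much smaller than $\log K$.

For a tuple $\mathbf X=(X_1,\dots,X_6)$ of subsets of $X$, let $\Omega(\mathbf X)$ be the set of tuples $(x,x',y,y',a,a')\in\prod X_i$ satisfying
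$$(x-x')(y-y')=a-a'.\tag{12}$$
Among all $\mathbf X$ with $\Omega(\mathbf X)\ne\emptyset$, and all nonempty $Z\subseteq X$, minimize
$$\tau(\mathbf X,Z)=2\sum_{i=1}^6\log|X_i-Z|-\log|\Omega(\mathbf X)|-(7+\varepsilon)\log|Z|.$$

We have $|\Omega|\le\prod_{i\le5}|X_i|$ and $|X_i-Z|\ge\max(|X_i|,|Z|)$. Hence $\tau\ge-\varepsilon\log|Z|$.

For $x,x'\in X$ we have $|(x-x')X-X|\le K^4|X|$. By Cauchy–Schwarz, taking all seven sets equal to $X$ gives $|\Omega|\ge K^{-4}|X|^5$, and so $\tau\le16\log K-\varepsilon\log|X|$. Every minimizer therefore satisfies
$$|Z|\ge K^{-16/\varepsilon}|X|.\tag{13}$$

Fix a minimizer, and let $z$ be uniform on $Z$.

**Lemma 6.1.** *Let $\Lambda$ be a subring, let $\pi$ be the additive quotient map modulo $\Lambda$, and put $h=\mathbf H(\pi z)$. Let $\mathbf u=(u_1,\dots,u_6)=(x,x',y,y',a,a')$ be any random element of $\Omega=\Omega(\mathbf X)$. Put $d_i=d(\pi u_i,\pi z)$. Then*
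$$2(d_1+d_2+d_3+d_4)+d_5+d_6+\mathcal I\le\varepsilon h+\log|\Omega|-\mathbf H(\mathbf u),\tag{14}$$
*where*
$$\mathcal I=\tfrac12\mathbf I(\pi y;x,x',y')+\tfrac12\mathbf I(\pi y';x,x',y).$$
*The same holds with $(x,x')$ and $(y,y')$ interchanged in $\mathcal I$.*

*Proof.* We construct a random competitor $(\mathbf X',Z')$. Write $h_i=\mathbf H(\pi u_i)$, and put
$$e=(x,x',(x-x')y-a)=(x,x',(x-x')y'-a').$$
With $I_0=\mathbf I(y,a;y',a'\mid e)$, we have
$$\mathbf H(\mathbf u)=\mathbf H(e)+\mathbf H(y,a\mid e)+\mathbf H(y',a'\mid e)-I_0.$$

Toss a fair coin. On heads, replace $(y',a')$ by a conditionally independent copy of $(y,a)$ given $(e,\pi y)$, and then condition on $\pi y$. The new tuple still solves (12). Its expected entropy is
$$\mathbf H(e\mid\pi y)+2\mathbf H(y,a\mid e,\pi y)=\mathbf H(e)+2\mathbf H(y,a\mid e)-2h_3+\mathbf I(\pi y;e).$$
On tails, do the same with $(y,a)$ and $(y',a')$ interchanged.

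We have $\mathbf I(\pi y;x,x',y')\le\mathbf I(\pi y;e)+I_0$, and similarly for $y'$. So, averaged over the coin, the new entropy is at least $\mathbf H(\mathbf u)-h_3-h_4+\mathcal I$. The overall law of $(x,x')$ is unchanged.

Next apply the corresponding operation on the $x$-side to each resulting distribution, using $e=(y,y',x(y-y')-a)$ and a new coin. This loses at most $h_1+h_2$ in expected entropy.

Both factors in (12) now lie in $\Lambda$, so the last two coordinates have the same image under $\pi$. Condition on that image. Given the first coin alone, it has the law of the original $\pi a$ or $\pi a'$. So this step loses at most $(h_5+h_6)/2$.

Each final distribution is supported on $\Omega(\mathbf X')$ for a tuple $\mathbf X'=(X',X',Y',Y',A',A')$. The random set $X'$ has the law of $X_i\cap(u_i+\Lambda)$, with $i$ uniform in $\{1,2\}$. The same holds for $Y'$ with $i\in\{3,4\}$, and for $A'$ with $i\in\{5,6\}$. We have shown that
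$$\mathbb E\log|\Omega(\mathbf X')|\ge\mathbf H(\mathbf u)-\sum_{i\le4}h_i-\tfrac12(h_5+h_6)+\mathcal I.$$

Let $Z'=Z\cap(z+\Lambda)$, with $z$ independent of everything else. Then $\mathbb E\log|Z'|=\log|Z|-h$. For any random element $b$ of a finite set $B$, Jensen's inequality gives
$$\mathbb E\log|B\cap(b+\Lambda)|\le\log|B|-\mathbf H(\pi b).$$
Apply this with $B=X_i-Z$ and $b=u_i-z$, for which $2\mathbf H(\pi b)=2d_i+h_i+h$. Combining the estimates,
$$\mathbb E\tau(\mathbf X',Z')-\tau(\mathbf X,Z)\le\varepsilon h+\log|\Omega|-\mathbf H(\mathbf u)-2\sum_id_i-\mathcal I+h-\tfrac12(h_5+h_6).\tag{15}$$
The left side is nonnegative by minimality. By (E1), $h-\frac12(h_5+h_6)\le d_5+d_6$. This proves (14). Performing the two operations in the other order proves the last assertion. ∎

Let $S$ be the subalgebra generated by $Z-Z$. By (13) and Ruzsa covering, $[X:S]\le K^{1+16/\varepsilon}$. It remains to show that $S$ is nilpotent.

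First apply the construction with $\Lambda=S$ and $\mathbf u$ uniform. Here $h=0$ and $Z'=Z$, and the right side of (15) is at most zero. So there is a minimizer with the same $Z$ and with $\mathbf X=(X',X',Y',Y',A',A')$, each set lying in one coset of $S$. We use this minimizer from now on.

Translating $X'$, $Y'$, $A'$ and $Z$ separately affects neither (12) nor (14). We may therefore assume that all four sets lie in $S$.

Let $\mathbf u$ be uniform on $\Omega$, and put $s=x-x'$. By a *module* we mean a left $S$-module that is an $\mathbb F$-vector space. For a vector $v$ in a module, put $h(v)=\mathbf H(zv)$. Apply Lemma 6.1 with $\Lambda=\{r\in S:rv=0\}$. On $S$, the map $\pi$ can be identified with $r\mapsto rv$, so
$$d(u_iv,zv)\le\varepsilon h(v),\qquad\mathbf I(yv;x,x',y')\le2\varepsilon h(v).\tag{16}$$

We also have, for every vector $w$,
$$\mathbb P(sv=w)\le2^{-(1-\varepsilon)h(v)}.\tag{17}$$
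To see this, suppose the event has positive probability, and condition $\mathbf u$ on it. Then $\log|\Omega|-\mathbf H(\mathbf u)=-\log\mathbb P(sv=w)$. The variables $\pi x$ and $\pi x'$ now determine each other, so the second form of $\mathcal I$ is at least $\mathbf H(\pi x)$. Also $2d_1\ge h(v)-\mathbf H(\pi x)$. Thus the left side of (14) is at least $h(v)$, which gives (17).

### 6.3 Vectors of minimal entropy

**Lemma 6.2.** *Every nonzero module $M$ contains a nonzero vector killed by $S$.*

*Proof.* Suppose not. Since $Z-Z$ generates $S$, we have $h(v)>0$ for all $v\ne0$. The value $h(v)$ depends only on a partition of the finite set $Z$. So we can choose $v\ne0$ minimizing it. Put $h=h(v)\le\log|X|$ and $\eta=\varepsilon h$.

**Step 1: an approximate subgroup.** If $\eta\le\eta_0$, then (16), (E4) and (E1) give a finite subgroup $H\le M$ with $|\log|H|-h|\le24\varepsilon h$. This subgroup is nontrivial, which is impossible over $\mathbb Q$. Over $\mathbb F_p$ it has fewer than $p$ elements, which is also impossible.

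So $\eta>\eta_0$, and constants can be absorbed in $O(\eta)$. By (E4), there is a finite $A\subseteq M$ with
$$d(U_A,zv)=O(\eta),\qquad\log|A|=h+O(\eta),\qquad|A-A|\le2^{O(\eta)}|A|.$$
Put $B=A-A$. Plünnecke–Ruzsa and Ruzsa covering give $|4B|\le2^{O(\eta)}|A|$ and $[4B:B]\le2^{O(\eta)}$.

**Step 2: $B$ is almost invariant.** Let $\alpha,\alpha'$ be uniform on $A$, independent of each other and of $\mathbf u$. By (16), (E1) and (E2), any signed sum of at most three independent variables, each distributed as $\alpha$ or as some $u_iv$, has entropy at most $h+O(\eta)$.

For a fixed value of $s$, put $r(s)=\mathbf H(\alpha'+s\alpha)-\log|A|\ge0$. Fix a value of $\omega=(x,x',y')$, and let $\xi$ be $yv$ conditioned on it. Then
$$\begin{aligned}\mathbf H(\alpha'+s\alpha)&\le\mathbf H(\alpha'+s\xi)+\mathbf H(s\alpha+s\xi)-\mathbf H(s\xi)\\&\le\mathbf H(\alpha'+s\xi)+\mathbf H(\alpha+\xi)-\mathbf H(\xi).\end{aligned}$$
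The first line follows from (E2). The second is the data-processing inequality $\mathbf I(s\alpha;s\alpha+s\xi)\le\mathbf I(\alpha;\alpha+\xi)$.

Now average over $\omega$. By (16), the average of $\mathbf H(\alpha+\xi)-\mathbf H(\xi)$ is $O(\eta)$. By (12), $syv=sy'v+av-a'v$. So the average of $\mathbf H(\alpha'+s\xi)$ is at most
$$\mathbf H(\alpha'+av-a'v)\le\mathbf H(\alpha'+av-\alpha)+\mathbf H(\alpha-a'v)-\mathbf H(\alpha)\le h+O(\eta),$$
using (E3). Hence $\mathbb E\,r(s)=O(\eta)$. With probability at least $1/2$ we therefore have $r(s)=O(\eta)$. Call these values of $s$ *good*.

Two independent copies of $\alpha'+s\alpha$ coincide with probability at least $2^{-r(s)}/|A|$. This probability is at most $|G_s|/|A|^2$, where $G_s=\{w\in B:sw\in B\}$. Thus $|G_s|\ge2^{-r(s)}|A|$. Covering $2B$ by translates of $G_s-G_s$ gives
$$[s(2B):B]\le2^{O(\eta)}\qquad\text{for good }s.\tag{18}$$

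**Step 3: a smaller almost invariant set.** As is customary in sum–product arguments, we intersect with a dilate. For positive integers $\lambda$, put
$$B_\lambda=\{w\in2B:\lambda w\in2B\}.$$
Partition $B_\lambda$ according to translates of $B$ containing $w\in2B$ and $(\lambda+1)w\in4B$. Differences within a part lie in $B_{\lambda+1}$. Hence
$$|B_{\lambda+1}|\ge2^{-O(\eta)}|B_\lambda|.$$

We have $\log|B_1|\ge h-O(\eta)$. Over $\mathbb Q$, $B_\lambda=\{0\}$ for large $\lambda$. Over $\mathbb F_p$, averaging gives some $1\le\lambda<p$ with
$$|B_\lambda|\le1+\frac{|2B|^2}{p-1}\le2^{(1-\delta)h+O(\eta)},$$
because $\log p\ge(1+\delta)h$. In either case we can therefore fix $\lambda$ with
$$(1-\delta/2)h-O(\eta)\le\log|B_\lambda|\le(1-\delta/2)h.$$

For good $s$, partition $B_\lambda$ according to translates of $B$ containing $w$, $\lambda w$, $sw$ and $s(\lambda w)$. By (18), $2^{O(\eta)}$ parts suffice. Every difference $w$ of two elements of one part satisfies $w,sw\in B_\lambda$.

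Since $\varepsilon$ is small, a largest part has at least two elements. So at least $2^{-O(\eta)}|B_\lambda|$ nonzero vectors $w\in B_\lambda$ satisfy $sw\in B_\lambda$. Averaging over $s$ gives a fixed $w\ne0$ with $\mathbb P(sw\in B_\lambda)\ge2^{-O(\eta)}$.

By the choice of $v$, we have $h(w)\ge h$. Hence (17) gives
$$2^{-O(\varepsilon h)}\le\mathbb P(sw\in B_\lambda)\le|B_\lambda|\,2^{-(1-\varepsilon)h}\le2^{-(\delta/2-\varepsilon)h}.$$
This is false when $c$ is small enough. ∎

To finish, let $M_0=\{v\in S:S^mv=0\text{ for some }m\}$, which is a submodule of $S$. Suppose $M_0\ne S$. Lemma 6.2, applied to $S/M_0$, gives $v\notin M_0$ with $Sv\subseteq M_0$. Since $Z-Z$ is finite, $S^m(Z-Z)v=0$ for some $m$. Since $Z-Z$ generates $S$, it follows that $S^{m+1}v=0$, a contradiction.

Thus $M_0=S$. In particular, $S^m(Z-Z)=0$ for some $m$, and so $S^{m+1}=0$. This proves Theorem C. ∎
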